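\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\renewcommand{\paragraph}[1]{{\medskip\par\noindent\bf #1.}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\Tr}{Tr}

\title{The Local Randomness of Tabulation Hashing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
P\v{a}tra\c{s}cu and Thorup showed, with a separate argument for each application, that simple tabulation hashing does much better than its 3-independence suggests. We prove a theorem that covers every \emph{local} algorithm, meaning one that adaptively inspects a limited part of the hash table.

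On any $n$ keys, an algorithm that inspects $k\ge\lg n$ bins of constant expected load distinguishes simple tabulation with $c$ characters from a fully random function with advantage at most $k^{O(c)}/n$. If it starts from a worst-case query key, the bound is $k^{O(c)}/\sqrt n$. Both powers of $n$ are optimal. Fully random analyses therefore transfer with their exact constants, for example Knuth's formula for linear probing. For any $d$-independent tabulation scheme, the first bound becomes $k^{O(cd)}/n^{(d-1)/2}$.

For $k=O(\lg n)$, tables are not needed. Any hash function whose output bits are independent of each other, each with large enough constant independence, fools all local algorithms with any polynomially small error. In particular, constant independence suffices for cuckoo hashing with such functions.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

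Most hashing algorithms are first analyzed with a fully random hash function. Such analyses are often very precise, and one would like to keep their conclusions when the function is replaced by something that can be implemented.

The usual route is the $d$-independence of Wegman and Carter~\cite{WC81}. For several basic algorithms, it calls for $d=\Theta(\lg n)$. P\v{a}tra\c{s}cu and Thorup~\cite{PT12} instead studied one fast scheme, \emph{simple tabulation}. It splits a key into $c$ characters, looks each one up in its own random table, and returns
\[ h(x)=T_1[x_1]\oplus\cdots\oplus T_c[x_c]. \]
They proved that this 3-independent scheme works for chaining, linear probing, cuckoo hashing and minwise hashing. Their approach has two costs. Every new algorithm needs a new analysis of the dependencies between keys. Also, the bounds for chaining and linear probing lose factors that grow quickly with $c$, although the experiments in~\cite{PT12} show no such loss for linear probing.

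Here we show that the whole \emph{distribution} of the table around a key is nearly the same as with fully random hashing. Thus the fully random analysis of a hash table operation can be reused as a black box.

\paragraph{Local algorithms}
Fix a set $S$ of $n$ keys and a disjoint set $Q$ of $j$ \emph{query keys}. Let $h$ hash keys into a set $R$ of fixed-length bit strings. A \emph{local algorithm with budget $k$} knows $S$ and $Q$, and is told $h(q)$ for each $q\in Q$. It then adaptively performs two kinds of operations.
\begin{itemize}
\item \emph{Scan} a value $v\in R$, learning all $x\in S$ with $h(x)=v$. At most a fraction $k/n$ of $R$ may be scanned in total.
\item \emph{Draw} a uniformly random key of $S$ that it has not yet seen, learning the key and its hash value. At most $k$ keys may be drawn.
\end{itemize}
Computation is free. The \emph{advantage} of the algorithm is the total variation distance between its transcript under $h$ and its transcript under a fully random function.

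We regard several hash functions as parts of one hash value. If $h=(h_0,h_1)$ addresses two tables with $m$ bins each, then listing a bin of either table, along with the other choice of each key in it, uses budget $n/m$. The following are all local.
\begin{itemize}
\item Finding the cost of an operation in chaining or linear probing.
\item Exploring the component of a key in the cuckoo graph.
\item Tracing the earlier choices that determine the height of a ball in two-choice allocation.
\item Deciding whether a Bloom filter reports a false positive.
\item Computing any statistic of the keys that hash below a small threshold.
\end{itemize}

Local algorithms are fooled by $O(k+\lg n)$-independence, by inclusion--exclusion. In general, constant independence cannot give every polynomially small error, since minwise bias $\eps$ requires $\Omega(\lg\frac1\eps)$-independence~\cite{PT16}. For cuckoo hashing, $O(\lg n)$-independence suffices~\cite{PR04}, and Cohen and Kane~\cite{CK09} gave 5-independent functions that do not. Whether some constant suffices is open.

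High independence is available in constant time from Siegel's construction~\cite{Sie04} or from double tabulation~\cite{Tho13}. Other schemes were designed to support broad classes of analyses more cheaply. These include the functions of~\cite{DW03,ADW14} for random graphs, mixed tabulation~\cite{DKRT15}, and tornado tabulation~\cite{BBKHT23}. The last two are the closest to our work. They add randomly derived characters so that, with high probability, the keys selected by some output bits are hashed fully randomly by the other bits. Bercea et al.~\cite{BBKHT23} call this \emph{local uniformity}, and use it to match the fully random cost of linear probing. Their results allow samples almost as large as a character table and have explicit constants, and ours do not subsume them.

For simple tabulation itself, later work treated further applications individually, such as two choices~\cite{DKRT16} and non-empty bins~\cite{AT19}. The latter paper determines the probability that a bin is non-empty up to $O(n^{-1/c})$ when there are $\Theta(n)$ bins.

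\subsection{Our results}

\paragraph{Tabulation schemes}
A \emph{tabulation scheme with $c$ lookups} maps keys to strings of $c$ characters by any fixed injection, and then applies simple tabulation. Every such scheme is 3-independent. Thorup and Zhang~\cite{TZ12} give explicit schemes that are 5-independent with fewer than twice the lookups of simple tabulation, and $d$-independent with $O(d)$ times as many.

\begin{theorem}\label{thm:tab}
Let $h$ be a $d$-independent tabulation scheme with $c$ lookups, where $d\ge3$. Let $k\ge\max\{d,\lg n\}$. Every local algorithm with budget $k$ and $j$ query keys has advantage at most
\[ k^{O(cd)}\cdot n^{-(d-1-j)/2}, \]
where the hidden constant is absolute. For simple tabulation, the advantage is at most $k^{O(c)}/n$ with no query key, and at most $k^{O(c)}/\sqrt n$ with one.
\end{theorem}

Thus simple tabulation fools every local algorithm with one query key, for budgets up to $n^{\Omega(1/c)}$. More independence lowers the error. For constant $c$ and polylogarithmic budgets, the power of $n$ does not depend on $c$. For simple tabulation it is optimal for each of $j=0,1,2$ (Observation~\ref{obs:lower}).

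Suppose that a property of a stored key can be decided locally, starting from that key. Starting from a drawn key, we see that the expected \emph{number} of keys with the property is within
\begin{equation}\label{eq:count}
k^{O(cd)}\cdot n^{-(d-3)/2}
\end{equation}
of its fully random value. For constant $c$ and polylogarithmic $k$, this is $\tO(1)$ for simple tabulation and $\tO(1/n)$ for any 5-independent tabulation scheme. The latter is small enough to transfer statements about all keys at once.

\paragraph{Independent bits}
In a tabulation scheme, different output bits use different bits of the tables, so they are independent of each other. For logarithmic budgets, we need no other feature of tabulation.

\begin{theorem}\label{thm:bits}
For all constants $C,\gamma,j$ there is a constant $D$ such that the following holds for large $n$. Let $h$ be the concatenation of at most $n$ independently chosen hash functions, each of which has $s\le\lg n$ output bits and is $Ds$-independent. Then every local algorithm with budget $C\lg n$ and $j$ query keys has advantage at most $n^{-\gamma}$.
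\end{theorem}

With $s=\lg n$, this is the familiar guarantee for logarithmic independence. With $s=1$, the independence is constant, and the one-bit functions can come from arbitrary families. Cuckoo hashing, logarithmic run lengths in linear probing, and minwise bias $n^{-\gamma}$ all follow.

It was noted in~\cite{PT12} that no example was known of polynomial hashing outperforming its independence. Theorem~\ref{thm:bits} gives one: a polynomial of constant degree over a field of $O(\lg^2 n)$ bits, with suitably chosen output bits (\S\ref{sec:poly}).

\paragraph{Tables of constant size}
The proof of Theorem~\ref{thm:bits} also handles simple tabulation with many characters.

\begin{theorem}\label{thm:many}
Against simple tabulation with $c$ characters, every local algorithm with budget $k\ge1$ and at most one query key has advantage at most $2^{-k}+2^{O(k+c)}/\sqrt n$.
\end{theorem}

Hence there is an absolute constant $\delta>0$ such that the advantage is $n^{-\Omega(1)}$ whenever $c,k\le\delta\lg n$. For keys of $O(\lg n)$ bits, each table then needs only constantly many entries. The range of $c$ is optimal up to the value of $\delta$, since in $S=\{0,1\}^{\lg n}$ any three keys reveal the hash value of a fourth.

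\paragraph{Applications}
Section~\ref{sec:apps} works out three examples, with $c=O(1)$.
\begin{itemize}
\item Linear probing with simple tabulation at fixed fill $1-\eps$ uses $\frac12(1+1/\eps^2)+o(1)$ expected probes per insertion, as with full randomness. The bound in~\cite{PT12} is $O(1/\eps^2)$ with a constant depending on $c$.
\item Cuckoo hashing with a stash of constant size $t\ge0$ fails with probability $O(n^{-t-1})$, for every function with independent output bits of large enough constant independence.
\item In two-choice allocation with simple tabulation, the expected number of bins of each load is within $\tO(1)$ of its fully random value.
\end{itemize}

\paragraph{Limitations}
We do not settle the question of Cohen and Kane for arbitrary $d$-independent families, whose output bits may be correlated. We make no claim about global statistics, such as the load of a bin that receives half the keys. Our constants are not tuned for practical sizes, and we do not claim that the exponent in Theorem~\ref{thm:tab} is optimal for $d>3$.

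\paragraph{Techniques}
A local algorithm cannot choose which keys it finds, so they form a random subset of $S$. On a random subset, tabulation is very likely to be fully independent. The difficulty is that the algorithm also learns that none of the \emph{other} keys hash into the scanned region, and this event involves almost all of $S$.

Its probability is about $e^{-k}$. Inclusion--exclusion estimates it with a loss of $e^{O(k)}$, which is affordable in Theorems~\ref{thm:bits} and~\ref{thm:many}. For Theorem~\ref{thm:tab}, we fix the hash values of the frequent characters and expand the probability along chains of keys that share infrequent ones. The sum over long chains then decays geometrically, and the main error comes from short linear relations among keys.

\paragraph{Notation}
We write $\lg$ for $\log_2$, and $\tO$ hides factors polylogarithmic in $n$. As in~\cite{PT12}, a character is tagged with its position, and a key of a tabulation scheme is viewed as a set of $c$ characters. We also view this set as a vector over $\F_2$. The hash values of a set of keys are independent and uniform if and only if the keys are linearly independent. We write $h|_A$ for the restriction of $h$ to $A$.

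\section{Empty Regions}\label{sec:empty}

This section reduces all three theorems to a lower bound on the probability that a region of $R$ receives no further keys. Bounding a distance by one-sided estimates for transcripts is standard in cryptography~\cite{Pat08}. Throughout, $k$ is a positive integer with $28k\le n$.

\begin{lemma}\label{lem:empty}
For each ordering $\sigma$ of $S$, let $\eta(\sigma)\ge0$ be such that the following holds. For every $a\le7k$ and $A=\{\sigma_1,\dots,\sigma_a\}$, every $y:A\cup Q\to R$, and every $W\subseteq R$ of density $p\le k/n$,
\begin{equation}\label{eq:empty}
\Pr\big[h|_{A\cup Q}=y\ \text{ and }\ h(S\setminus A)\cap W=\emptyset\big]
\ \ge\ (1-\eta(\sigma))\,|R|^{-a-j}(1-p)^{n-a}.
\end{equation}
Then every local algorithm with budget $k$ has advantage at most $\E[\eta(\sigma)]+2^{-6k}$, where $\sigma$ is uniformly random.
\end{lemma}

\begin{proof}
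Fix the algorithm's own coins. Consider a possible transcript in which the keys $A$ are seen, the values of $A\cup Q$ are $y$, and the set $W$ is scanned. Its probability is the left side of~\eqref{eq:empty}, times a factor for the draws that does not depend on the hash family. For a fully random function, the left side is $|R|^{-|A|-j}(1-p)^{n-|A|}$. If $P$ and $P_0$ are the distributions of the transcript under $h$ and under full randomness, the advantage is $\E_{P_0}[\max\{0,1-P/P_0\}]$.

Now run the algorithm with full randomness. At any time, the values of the unseen keys are independent and uniform among the unscanned values. Given the number of new keys that an operation reports, they therefore form a uniformly random set of unseen keys. So we can generate the experiment by first choosing $\sigma$ uniformly and reporting new keys in the order $\sigma$. If $|A|\le7k$, then $1-P/P_0\le\eta(\sigma)$ by~\eqref{eq:empty}.

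The $i$-th distinct scanned value catches each unseen key independently with probability $1/(|R|-i+1)$. Hence the number of keys first seen in scans is dominated by a binomial variable with mean at most $k$. By the Chernoff bound, it exceeds $6k$ with probability at most $2^{-6k}$. The draws add at most $k$ keys.
\end{proof}

\section{Tabulation Schemes}\label{sec:tab}

This section proves Theorem~\ref{thm:tab}. We begin with the matching lower bounds.

\begin{observation}\label{obs:lower}
Consider simple tabulation with $c\ge3$ and $|R|\ge n$. For $j=0,1,2$, there are key sets on which a local algorithm with budget $3$ and $j$ query keys has advantage $\Omega(n^{-(2-j)/2})$.
\end{observation}

\begin{proof}
The algorithm draws $3-j$ keys, so that it knows three hash values. If the sum of the three keys is another key $x\in S$, it scans the xor of the three values. It finds $x$ there with certainty under tabulation, and with probability $1/|R|$ under full randomness. It remains to make such an $x$ likely to exist.

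For $j=0$, let $S$ be a $\sqrt n\times\sqrt n$ grid. Three random keys are corners of a rectangle with probability $\Omega(1/n)$. For $j=1$, let $q=(0,0,0)$, and let $S$ consist of all keys $(a,b,0)$, $(a,0,b)$ and $(0,a,b)$ with $1\le a,b\le\sqrt{n/3}$. With probability $\Omega(1/\sqrt n)$ we draw keys of the form $(a,b,0)$ and $(a,0,b')$, and then $x=(0,b,b')$. For $j=2$, let $Q=\{0,1\}\times\{0\}$ and $S=\{0,1\}\times\{1,\dots,n/2\}$. Then $x$ always exists. Unused positions are padded with a fixed character.
\end{proof}

For the upper bound, assume $j\le d-2$, as otherwise there is nothing to prove. Replacing $k$ by $\lceil k\rceil^2$, we may assume that $k$ is an integer and $2^{-k}\le n^{-d}$. We may also assume
\begin{equation}\label{eq:small}
44k(9k)^c\le\sqrt n,
\end{equation}
since otherwise the claimed bound exceeds $1$.

\subsection{Counting Relations}

A \emph{relation} is a nonempty subset of $S$ whose sum lies in the span of $Q$. By $d$-independence, a relation has at least $d+1-j$ keys. For $Q=\emptyset$, the following bound is due to Dahlgaard et al.~\cite{DKRT15}, with a better constant.

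\begin{lemma}\label{lem:relations}
At most $\big((t+j)^c\sqrt n\big)^t$ tuples in $S^t$ have their sum in the span of $Q$.
\end{lemma}

\begin{proof}
For each key of such a tuple and each position, record a query key with the same character if there is one. Otherwise record the first key of the tuple with that character. There are at most $(t+j)^{ct}$ records.

Choose a uniformly random tuple among those counted that have a given record. It is determined by its distinct characters that occur in no query key. Each of these occurs in an even number of the $t$ keys, hence in at least two, at places fixed by the record. By Shearer's inequality~\cite{CGFS86}, twice the entropy of the tuple is at most the sum of the entropies of its keys, which is at most $t\lg n$. So at most $n^{t/2}$ tuples have this record.
\end{proof}

For an ordering $\sigma$ of $S$, define
\[ \Gamma(\sigma)=\sum_{(B,U_0)}(11k/n)^{|U_0|-1}. \]
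The sum is over disjoint sets $B\subseteq\{\sigma_1,\dots,\sigma_{7k}\}$ and $U_0\subseteq S$ such that $1\le|U_0|\le k$ and $B\cup U_0$ is a relation.

\begin{lemma}\label{lem:gamma}
$\E[\Gamma(\sigma)]\le k^{O(cd)}\,n^{-(d-1-j)/2}$.
\end{lemma}

\begin{proof}
A fixed $B$ lies among the first $7k$ keys with probability at most $(7k/n)^{|B|}$. A relation of size $t$ can be split in at most $2^t$ ways, so it contributes at most $2^t(11k/n)^{t-1}$. Only sizes $t\le8k$ occur, so $t+j\le9k$. By Lemma~\ref{lem:relations},
\[ \E[\Gamma(\sigma)]\le n\sum_{t\ge d+1-j}\left(\frac{22k(9k)^c}{\sqrt n}\right)^t. \]
By~\eqref{eq:small}, the sum is at most twice its first term.
\end{proof}

We will prove~\eqref{eq:empty} with
\begin{equation}\label{eq:eta}
\eta(\sigma)=k^{O(cd)}\big(n^{-d}+\Gamma(\sigma)\big).
\end{equation}
The theorem then follows from Lemmas~\ref{lem:empty} and~\ref{lem:gamma}.

\subsection{Freezing the Frequent Characters}

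Fix $\sigma,A,y,W,p$ as in Lemma~\ref{lem:empty}, and let $S'=S\setminus A$. If $A\cup Q$ is linearly dependent, then $A$ contains a relation. Taking one of its keys as $U_0$ shows that $\Gamma(\sigma)\ge1$, and~\eqref{eq:empty} is trivial. So assume that $A\cup Q$ is linearly independent. The event $h|_{A\cup Q}=y$ then has probability $|R|^{-a-j}$. \emph{For the rest of this section, we condition on this event.}

For $x\in S'$ and $X\subseteq S'$, define
\[ \xi_x=\frac{\one[h(x)\in W]-p}{1-p},\qquad
\xi_X=\prod_{x\in X}\xi_x,\qquad
V_X=\prod_{x\in X}(1-\xi_x)=\frac{\one[h(X)\cap W=\emptyset]}{(1-p)^{|X|}}. \]
Our goal is $\E[V_{S'}]\ge1-\eta(\sigma)$. Since $p\le1/2$, we have $|\xi_x|\le1$. If $h(x)$ is uniform, then $\E[\xi_x]=0$ and $\E|\xi_x|=2p$. Call $U\subseteq S'$ \emph{independent} if $A\cup Q\cup U$ is linearly independent. For nonempty independent $U$,
\begin{equation}\label{eq:indep}
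\E[\xi_U]=0\qquad\text{and}\qquad \E|\xi_U|=(2p)^{|U|}.
\end{equation}

Let $\theta=1/(16ck)$. A character is \emph{frozen} if it occurs in a key of $A\cup Q$, or in more than $\theta n$ keys of $S$. The other characters are \emph{free}. Each position has at most $8k+16ck$ frozen characters. We write $\E^*$ for expectation given the table entries of all frozen characters. Our conditioning involves only frozen characters, so under $\E^*$ the free entries are independent and uniform.

Consider a sequence $U$ of distinct keys from $S'$. A key of $U$ is \emph{open} if it has a free character that occurs in no earlier key of $U$. The first such character is its \emph{lead}. The other keys are \emph{closed}. Let $\op(U)$ be the number of open keys. Under $\E^*$, the open keys have independent uniform hash values, so
\begin{equation}\label{eq:open}
\E^*|\xi_U|\le(2p)^{\op(U)}.
\end{equation}
Call $U$ \emph{admissible} if it has at most $k$ keys, at most $d$ of them are closed, and each key that directly follows an open key contains that key's lead. The empty sequence is admissible.

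\begin{lemma}\label{lem:admissible}
There is a number $M=k^{O(cd)}$, depending only on $k,c,d$, such that
\[ \sum_{U\text{ admissible}}4^{|U|}(2p)^{\op(U)}\le M. \]
\end{lemma}

\begin{proof}
An open key contributes a factor $8p$, and a closed key a factor $4$. A sequence with $i$ closed keys has $i+1$ runs of open keys, some possibly empty. The first key of a run has at most $n$ choices. Each further key has at most $\theta n$ choices, since it must contain a given free character. As $8p\theta n\le1/2$, the total weight of the choices for a run is at most $1+2\cdot8pn\le17k$.

Every character of a closed key is frozen or occurs earlier in the sequence. So a closed key has at most $(9k+16ck)^c\le(25ck)^c$ choices. We can take $M=\sum_{i=0}^d(17k)^{i+1}\big(4(25ck)^c\big)^i$.
\end{proof}

Call two keys of $S'$ \emph{adjacent} if they share a free character. Each key is adjacent to at most $c\theta n$ keys. We need a standard bound on connected sets.

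\begin{lemma}\label{lem:connected}
Let $L\subseteq S'$. The sum of $(4p)^{|U\setminus L|}$, over all sets $U$ with $L\subseteq U\subseteq S'$ in which every connected component meets $L$, is at most $e^{|L|}$.
\end{lemma}

\begin{proof}
Let $F_i(L)$ be the part of the sum in which all keys of $U$ are within distance $i$ of $L$, measured inside $U$. Then $F_0(L)=1$. For $i\ge1$, let $L'$ be the set of keys at distance exactly one. Then $U\setminus L$ is counted in $F_{i-1}(L')$. Summing over all sets $L'$ of neighbors of $L$ and using induction,
\[ F_i(L)\le\sum_{L'}(4p)^{|L'|}e^{|L'|}\le(1+4ep)^{c\theta n|L|}\le e^{|L|}, \]
because $4ep\cdot c\theta n\le4e/16<1$.
\end{proof}

\subsection{Expanding Along Chains of Keys}

Fix a total order on keys. For $Y_0\subseteq Y\subseteq S'$, telescoping the product over $Y_0$ gives
\begin{equation}\label{eq:telescope}
V_Y=V_{Y\setminus Y_0}-\sum_{x\in Y_0}\xi_xV_{Y_x},
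\qquad\text{where } Y_x=Y\setminus\{x'\in Y_0: x'\ge x\}.
\end{equation}
We apply this identity repeatedly, in the spirit of the cluster expansions behind the Lov\'asz local lemma~\cite{SS05}.

For each $X\subseteq S'$ we build a tree. A node is a pair $(U,Y)$, where $U$ is an admissible sequence and $Y\subseteq X$ is disjoint from $U$. Its \emph{value} is $\E^*[\xi_UV_Y]$. The root is $(\emptyset,X)$. A node is a leaf in the following cases:
\begin{enumerate}
\item $U$ is not independent;
\item $U$ is independent and has $d$ closed keys;
\item $U$ is independent and has $k$ keys.
\end{enumerate}
At any other node we choose $Y_0$ as follows. If $U$ ends in an open key, then $Y_0$ consists of the keys of $Y$ that contain its lead. If $U$ is empty or ends in a closed key, then $Y_0=Y$. The children are the nodes $(Ux,Y_x)$ for $x\in Y_0$. Their sequences are admissible.

By~\eqref{eq:telescope}, the value of an internal node is $\E^*[\xi_UV_{Y\setminus Y_0}]$ minus the values of its children. If $U$ ends in an open key $x$, this first term is zero. Indeed, the lead of $x$ occurs in no other key of $U$ and in no key of $Y\setminus Y_0$, and $\xi_x$ has mean zero over that one table entry. Otherwise the first term is $\E^*[\xi_U]$. Therefore
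\begin{equation}\label{eq:tree}
\E^*[V_X]=\Phi_X+\sum_{\text{leaves }(U,Y)}(-1)^{|U|}\,\E^*[\xi_UV_Y],
\end{equation}
where $\Phi_X$ is the sum of $(-1)^{|U|}\E^*[\xi_U]$ over the internal nodes that do not end in an open key.

The tree does not depend on any hash values. The root contributes $1$ to $\Phi_X$, and all other internal nodes have nonempty independent $U$. By~\eqref{eq:indep}, \eqref{eq:open} and Lemma~\ref{lem:admissible},
\begin{equation}\label{eq:phi}
\E[\Phi_X]=1,\qquad\text{and always}\qquad \Phi_X\le M.
\end{equation}

Different nodes of one tree have different underlying \emph{sets} $U$. To see this, suppose that the path to $U$ passes through $(U',Y)$ and continues with $x$. The keys of $Y_0$ that remain in $Y_x$ are all smaller than $x$. Hence $x$ is the largest key of $U\cap Y_0$, and the set $U$ determines the path.

Let $\mathcal L$ be the family of sets that occur at a leaf of the tree of some $X\subseteq S'$, and put
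\[ \Delta=\sum_{U\in\mathcal L}2^{|U|}\,\E^*|\xi_U|. \]
This is a function of the frozen entries.

\begin{lemma}\label{lem:bootstrap}
$\E[V_{S'}]\ge1-2M\,\E[\Delta]$.
\end{lemma}

\begin{proof}
Fix the frozen entries, and let $Z=\max_{X\subseteq S'}\E^*[V_X]$. At a leaf $(U,Y)$, split $Y$ into the set $Y_1$ of keys adjacent to a key of $U$, and the rest $Y_2$. We have
\[ 0\le V_{Y_1}\le(1-p)^{-c\theta n|U|}\le e^{|U|/8}\le2^{|U|}. \]
Under $\E^*$, the variable $V_{Y_2}$ is independent of $\xi_U$. So the leaf has absolute value at most $2^{|U|}\,\E^*|\xi_U|\cdot Z$. By~\eqref{eq:tree},
\[ \big|\E^*[V_X]-\Phi_X\big|\le Z\Delta\qquad\text{for all }X\subseteq S'. \]
In particular, $Z\le M+Z\Delta$.

If $\Delta\le1/2$, it follows that $Z\le2M$, and so $\E^*[V_{S'}]\ge\Phi_{S'}-2M\Delta$. If $\Delta>1/2$, this inequality also holds, because its right side is negative by~\eqref{eq:phi}. Now average over the frozen entries and use $\E[\Phi_{S'}]=1$.
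\end{proof}

\subsection{Summing Over the Leaves}

It remains to bound $\E[\Delta]=\sum_{U\in\mathcal L}2^{|U|}\,\E|\xi_U|$.

\paragraph{Independent leaves}
In cases 2 and 3, equation~\eqref{eq:indep} gives $\E|\xi_U|=(2p)^{|U|}$. In case 2 we have $|U|=\op(U)+d$, so by Lemma~\ref{lem:admissible} these sets contribute at most $M(2k/n)^d$. In case 3 we have $2^{|U|}=2^{-k}4^{|U|}$, so these sets contribute at most $M2^{-k}\le Mn^{-d}$.

\paragraph{Dependent leaves}
In case 1, removing the last key makes $U$ independent, since the parent is not a leaf. Hence
\[ 2^{|U|}\,\E|\xi_U|\le2^{|U|}(2p)^{|U|-1}=2(4p)^{|U|-1}. \]
The set $U$ contains a nonempty subset $U_0$ whose sum lies in the span of $A\cup Q$. Consecutive keys of an admissible sequence are adjacent unless the earlier one is closed, so $U$ has at most $d+1$ connected components.

Fix $U_0$. To specify $U$, choose a set $L_0$ with one key from each component that misses $U_0$, and then apply Lemma~\ref{lem:connected} with $L=U_0\cup L_0$. Since $4ep\le11k/n$, the sets $U\supseteq U_0$ contribute at most
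\[ 2(4p)^{|U_0|-1}\sum_{|L_0|\le d+1}(4p)^{|L_0|}e^{|U_0|+|L_0|}
\ \le\ 2e\,(1+11k)^{d+1}\,(11k/n)^{|U_0|-1}. \]
For each such $U_0$ we have $|U_0|\le k$, and there is a $B\subseteq A$ for which $B\cup U_0$ is a relation. So case 1 contributes at most $2e(1+11k)^{d+1}\,\Gamma(\sigma)$ in total.

Altogether, $\E[\Delta]\le k^{O(cd)}(n^{-d}+\Gamma(\sigma))$. With Lemma~\ref{lem:bootstrap}, this proves~\eqref{eq:empty} for the value of $\eta$ in~\eqref{eq:eta}, and Theorem~\ref{thm:tab} follows.

\section{Independent Bits}\label{sec:bits}

This section proves Theorems~\ref{thm:bits} and~\ref{thm:many}. We first show that it is enough for $h$ to be nearly independent on \emph{most} small subsets of $S$. We then show that constant independence of the bits gives this for subsets of logarithmic size.

\subsection{Independence on Most Subsets}

Inclusion--exclusion is a common way to use limited independence, for example in minwise hashing~\cite{Ind01}. Here the exceptional subsets may have much too large a probability of landing in $W$. We therefore use a form of inclusion--exclusion in which their probabilities never appear.

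\begin{lemma}\label{lem:typical}
Let $\eps\le1$, and let $\cG$ be a family of subsets of $S$ that is closed under taking subsets. Suppose that
\begin{enumerate}
\item for all $B\in\cG$ and all $y$, we have $\Pr[h|_{B\cup Q}=y]=(1\pm\eps)|R|^{-|B|-j}$;
\item a uniformly random subset of $S$ of size $27k$ lies outside $\cG$ with probability at most $\eps/n$.
\end{enumerate}
Then every local algorithm with budget $k$ has advantage at most $2^{-k}+2^{O(k)}\eps$.
\end{lemma}

\begin{proof}
Fix $A,y,W,p$ as in Lemma~\ref{lem:empty}, and let $S'=S\setminus A$. Define
\[ \cK=\{B\subseteq S' : |B|\le20k,\ A\cup B\in\cG\}. \]
Call $B\subseteq S'$ \emph{exposed} if $B\cup\{x\}\notin\cK$ for some $x\in S'$. All sets outside $\cK$ are exposed. Let $N(A)$ be the sum of $(k/n)^{|B|}$ over the exposed sets.

Let $X=\{x\in S':h(x)\in W\}$. We claim that
\begin{equation}\label{eq:sieve}
\one[X=\emptyset]\ \ge\ \sum_{B\in\cK}(-1)^{|B|}\,\one[B\subseteq X]\ -\sum_{B\in\cK\text{ exposed}}\one[B\subseteq X].
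\end{equation}
If $X=\emptyset$, the first sum is at most $1$. Otherwise fix $x\in X$, and cancel each $B\in\cK$ that contains $x$ against $B\setminus\{x\}$. Every set that remains in the first sum is exposed, so the right side is at most $0$.

Multiply~\eqref{eq:sieve} by $|R|^{a+j}\,\one[h|_{A\cup Q}=y]$ and take expectations. By assumption 1, the indicator for $B\in\cK$ becomes $(1\pm\eps)p^{|B|}$. Over all $B\subseteq S'$, we have $\sum(-p)^{|B|}=(1-p)^{n-a}$ and $\sum p^{|B|}\le e^k$. Hence
\[ |R|^{a+j}\Pr[h|_{A\cup Q}=y\text{ and }X=\emptyset]\ \ge\ (1-p)^{n-a}-\eps e^k-3N(A). \]
As $(1-p)^{n-a}\ge e^{-2k}$, inequality~\eqref{eq:empty} holds with
\[ \eta(\sigma)=e^{2k}\Big(\eps e^k+3\sum_{a\le7k}N(\{\sigma_1,\dots,\sigma_a\})\Big). \]

We bound $\E[N(A)]$ for a uniformly random set $A$ of size $a\le7k$. The sets $B$ with $|B|\ge20k$ contribute at most $\sum_{i\ge20k}k^i/i!\le20^{-20k}e^{20k}\le e^{-39k}$. A smaller $B$ is exposed only if $A\cup B\cup\{x\}\notin\cG$ for some $x\notin A\cup B$. For random $A$ and $B$, this has probability at most $n\cdot\eps/n$, by assumption 2 and closure under subsets. So $\E[N(A)]\le e^{-39k}+\eps e^k$. By Lemma~\ref{lem:empty}, the advantage is at most
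\[ 2^{-6k}+24k\,e^{-37k}+25k\,e^{3k}\eps\ \le\ 2^{-k}+2^{O(k)}\eps.\qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bits}}

Let $k=\lceil\max\{C,\gamma+1\}\lg n\rceil$ and $r=27k$. Write $h=(g_1,\dots,g_b)$, where $b\le n$ and each $g_i$ maps into $\F_2^s$ and is $d$-independent, with $d=Ds$. For $B\subseteq S$ and a nonzero vector $\chi=(\chi_x)_{x\in B\cup Q}$ with entries in $\F_2^s$, define
\[ \widehat g_i(\chi)=\E\Big[\prod_{x\in B\cup Q}(-1)^{\langle\chi_x,g_i(x)\rangle}\Big],\qquad
\beta_i(B)=\sum_{\chi\ne0}|\widehat g_i(\chi)|,\qquad \beta(B)=\sum_{i=1}^b\beta_i(B). \]
Set $\eps=n^{-D/50}$ and $\cG=\{B:\beta(B)\le\eps/2\}$. This family is closed under subsets. By Fourier inversion, $g_i$ takes any given values on $B\cup Q$ with probability $(1\pm\beta_i(B))2^{-s(|B|+j)}$. The $g_i$ are independent, so these probabilities multiply. This gives assumption 1 of Lemma~\ref{lem:typical}.

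For assumption 2, let $x_1,\dots,x_r$ be independent uniform keys from $S$. Fix $i$, and fix vectors $\chi_1,\dots,\chi_r$ and $(\chi_q)_{q\in Q}$, not all zero. Attach $\chi_l$ to $x_l$, and define $\widehat g_i(\chi)$ by the same product even if keys repeat. If at most $d$ of the vectors are nonzero, then $\widehat g_i(\chi)=0$ whenever the keys are distinct.

Otherwise, at least $f$ of $\chi_1,\dots,\chi_r$ are nonzero, where $f$ is the largest even integer with $f\le d-j$. Let $g_i'$ be an independent copy of $g_i$, and put
\[ \mu_l=\frac1n\sum_{x\in S}(-1)^{\langle\chi_l,\,g_i(x)+g_i'(x)\rangle}. \]
For $\chi_l\ne0$, this is an average of $n$ uniform signs that are $f$-independent. Its $f$-th moment is the same as for fully independent signs, so $\E[\mu_l^f]\le(f/n)^{f/2}$. Write $\widehat g_i(\chi)^2$ as an expectation over $g_i$ and $g_i'$, and average over the keys first. The query keys contribute only a sign, so
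\[ \E_{x_1,\dots,x_r}\big[\widehat g_i(\chi)^2\big]\ \le\ \E_{g_i,g_i'}\Big[\prod_{l=1}^r|\mu_l|\Big]\ \le\ (f/n)^{f/2}. \]
In the last step we kept $f$ factors with $\chi_l\ne0$, bounded the others by $1$, and used H\"older's inequality.

For large $n$, the keys are distinct with probability at least $1/2$. Conditioned on this, $\E|\widehat g_i(\chi)|\le2(f/n)^{f/4}$ in both cases. For large $D$ and $n$, we have $Ds/2\le f\le\sqrt n$. So a random set $B$ of size $r$ satisfies
\[ \E[\beta(B)]\ \le\ n\cdot2^{s(r+j)}\cdot2n^{-Ds/16}\ \le\ n^{-D/20}, \]
where the last step holds for a large enough constant $D$ because $r=O(\lg n)$. By Markov's inequality, $\Pr[B\notin\cG]\le2n^{-D/20}/\eps\le\eps/n$. Lemma~\ref{lem:typical} now bounds the advantage by $2^{-k}+2^{O(k)}n^{-D/50}$. This is at most $n^{-\gamma}$ for large enough $D$.\qed

\subsection{Proof of Theorem~\ref{thm:many}}

Round $k$ up to an integer and let $r=27k$. We may assume $r^2\le n$, as otherwise the bound is trivial. Let $\cG$ consist of the sets $B$ for which $B\cup Q$ is linearly independent. Assumption 1 of Lemma~\ref{lem:typical} holds with no error.

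Let $\Sigma_t$ be the sum of $t$ independent uniform keys of $S$. Adding an independent key cannot increase the largest point probability of a sum. By Cauchy--Schwarz, the most likely value of $\Sigma_4$ is $0$. So for $t\ge4$ and every vector $v$, Lemma~\ref{lem:relations} gives
\[ \Pr[\Sigma_t=v]\le\Pr[\Sigma_4=0]\le4^{4c}/n^2. \]
The same lemma shows that $\Sigma_3$ lies in the span of $Q$ with probability at most $4^{3c}/n^{3/2}$. There are no relations with fewer than three keys.

Now take $r$ independent keys, and apply a union bound over their subsets. Conditioning on distinct keys costs a factor of at most $2$. So a random $r$-set lies outside $\cG$ with probability at most $2^{O(k+c)}/n^{3/2}$. Apply Lemma~\ref{lem:typical} with $\eps=2^{O(k+c)}/\sqrt n$; if this exceeds $1$, there is nothing to prove.\qed

\subsection{Polynomials of Constant Degree}\label{sec:poly}

Suppose that keys have $\ell$ bits and we want $b$ output bits. Let $\F=\F_2(\tau)$ be a field of degree at least $bd\ell$ over $\F_2$, and view keys as polynomials in $\tau$ of degree below $\ell$. Choose $P(x)=\sum_{i<d}a_ix^i$ with uniform coefficients in $\F$, and output the bits
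\[ g_t(x)=\Tr\big(\tau^{td\ell}P(x)\big),\qquad t=0,\dots,b-1, \]
where $\Tr$ is the trace to $\F_2$.

Each $g_t$ is $d$-independent, because $P$ is. The maps $z\mapsto\Tr(a_iz)$ are independent uniform linear functionals on $\F$. The function $g_t$ depends only on their values on the basis elements $\tau^v$ with $td\ell\le v<(t+1)d\ell$. Hence the $g_t$ are independent, and Theorem~\ref{thm:bits} applies with $s=1$.

This family does have only constant independence. If $d$ is a power of two, each $g_t$ has degree at most $\lg d$ in the bits of the key. So the hash values sum to zero on every subspace of $2d$ keys.

\section{Applications}\label{sec:apps}

In this section $c$ is constant, $n$ is large, and table sizes are powers of two.

\subsection{Linear Probing}

\begin{corollary}
Store $n=(1-\eps)m$ keys in $m$ cells by linear probing with simple tabulation, where $n^{-1/(10c)}\le\eps\le1/2$. The expected number of probes to insert a new key $q$ is within $(\eps^{-1}\lg n)^{O(c)}/\sqrt n$ of its value under fully random hashing.
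\end{corollary}

\begin{proof}
We use the following tail bound from~\cite[\S3]{PT12}. For $\ell\le n^{1/(3c)}$ and any constant $\gamma$, the probability that some interval $I\ni h(q)$ with $|I|\ge\ell$ receives at least $|I|$ keys is at most $2e^{-\Omega(\eps^2\ell)}+(\ell/m)^\gamma$. Choose $\ell=\Theta(\eps^{-2}\lg n)$ so that this probability is at most $n^{-2}$. By the Chernoff bound, we can ensure the same under full randomness.

A maximal run of occupied cells receives exactly as many keys as it has cells. So, except with probability $n^{-2}$, any run containing $h(q)$ is shorter than $\ell$. In that case we get the correct cost by scanning the $2\ell+1$ cells around $h(q)$ and simulating the insertions of just the keys found. Cap the output of this local algorithm at $\ell+1$. By Theorem~\ref{thm:tab}, its two expectations differ by at most $\ell^{O(c)}/\sqrt n$. The exceptional event contributes $O(1/n)$.
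\end{proof}

For fixed $\eps$, the fully random value tends to $\frac12(1+1/\eps^2)$~\cite[\S6.4]{Knu98}.

\subsection{Cuckoo Hashing}

Let $h=(h_0,h_1)$ address two tables of size $m$, where $(1+\eps)n\le m=O(n)$ for a constant $\eps>0$. Each key is an edge between its two cells. The \emph{excess} of a component is its number of edges minus its number of vertices, if this is positive, and zero otherwise. The keys can be placed using a stash of size $t$ if and only if the total excess is at most $t$.

We use two facts about fully random hashing. For each constant $t\ge0$, the total excess exceeds $t$ with probability $O(n^{-t-1})$~\cite{KMW09}. Also, since the graph is subcritical, for each $\gamma$ there is a $C$ such that all components have at most $C\lg n$ vertices with probability $1-n^{-\gamma}$.

\begin{corollary}
For all constants $\eps>0$ and $t\ge0$, there is a constant $d$ with the following property. If the output bits of $h$ are independent and each is $d$-independent, then cuckoo hashing with a stash of size $t$ fails with probability $O(n^{-t-1})$. With any 5-independent tabulation scheme and no stash, it fails with probability $\tO(1/n)$.
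\end{corollary}

\begin{proof}
Take $\gamma=t+2$, and call a component \emph{small} if it has at most $C\lg n$ vertices. Let $Y'$ be the number of keys in components that are not small. Let $Y$ be the number of collections of at most $t+1$ small components, each with positive excess, whose total excess exceeds $t$. Failure implies $Y+Y'\ge1$.

Under full randomness, $\E[Y']\le n^{-t-1}$. If the total excess is at most $t$, then $Y=0$. If it is at most $2t+1$, then $Y\le2^{2t+1}$. It is larger with probability $O(n^{-2t-2})$, and always $Y\le(n+1)^{t+1}$. So $\E[Y]=O(n^{-t-1})$.

Name each component by its smallest key. Then $Y+Y'$ is a sum of $O(n^{t+1})$ indicators. Each is decided with budget $O(\lg n)$ by moving at most $t+1$ keys from $S$ to $Q$ and exploring their components. Theorem~\ref{thm:bits} with error $O(n^{-2t-2})$ gives the first claim. For $t=0$, both $Y$ and $Y'$ count keys with a local property, so~\eqref{eq:count} gives the second.
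\end{proof}

\subsection{Two Choices}

Insert $n$ keys in a fixed order into $m=\Theta(n)$ bins. Key $x$ goes to the less loaded of $h_0(x)$ and $h_1(x)$, with ties going to $h_0(x)$. Its \emph{height} is the load of that bin just after the insertion.

\begin{corollary}
For every $i\ge1$, the expected number of bins with load at least $i$ is within $\tO(1)$ of its fully random value for simple tabulation, and within $\tO(1/n)$ for any 5-independent tabulation scheme.
\end{corollary}

\begin{proof}
This number equals the number of keys of height $i$. Heights are known to be locally computable~\cite{MRVX12}, and we include a short argument. Given $x$, start with the set $B$ of its bins and go through the earlier keys in reverse order. Whenever a key has a choice in $B$, add its other choice to $B$. The keys met in this way determine the height of $x$, and they are found by scanning the bins of $B$.

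Under full randomness, each key enlarges $B$ by one with probability at most $2|B|/m$. So it multiplies the expectation of $|B|(|B|+1)\cdots(|B|+r-1)$ by at most $1+2r/m$. At the end, this expectation is at most $(r+1)!\,e^{2rn/m}$. Markov's inequality with $r=\lceil2\lg n\rceil$ gives $|B|=O(\lg n)$ with probability $1-n^{-2}$. Stop the exploration at that size, and apply~\eqref{eq:count} to the two properties ``the exploration is stopped'' and ``it finishes and finds height $i$''.
\end{proof}

\end{document}
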